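\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={16.5cm,22.5cm},centering]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\Xd}{\mathbb X}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\Tr}{\mathsf T}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Wc}{\mathcal W}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Div}{\operatorname{div}}

\title[Optimal correlation estimates for singular forces]{Optimal correlation estimates for Brownian particles\\ with square-integrable or Coulomb forces}
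\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $m$-particle correlation function of a mean-field Langevin system has the optimal size $O(N^{1-m})$, for every $m$, for two classes of unbounded forces. The first consists of all square-integrable forces, with no structural assumption. The second contains the repulsive Coulomb force in dimensions two and three, without cutoff; in dimension three the independent initial data are conditioned on an event of probability $1-o(1)$. The estimate holds in total variation, for whole trajectories, on any time interval on which the mean field is bounded. For the square-integrable forces considered by Duerinckx and Jabin, we also raise their short-time weighted $L^2$ bound from $O(N^{-m/2})$ to $O(N^{1-m})$, under a slightly stronger condition on the initial density. The main argument combines a cluster expansion of the Girsanov density for the singular part of the force with a continuation in the strength of the smooth part.
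\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\allowdisplaybreaks

\section{Introduction}

\subsection{General overview}
Let $N$ particles move in the phase space $\Xd=\T^d\times\R^d$ according to
\begin{equation}\label{eq:sde}
dX_i=V_i\,dt,\qquad dV_i=\frac1N\sum_{j:j\ne i}K(X_i-X_j)\,dt+\sqrt2\,dB^i,\qquad1\le i\le N,
\end{equation}
where the $B^i$ are independent standard Brownian motions. If the particles start independently with density $f_\circ$, then for large $N$ each of them should follow the Vlasov--Fokker--Planck equation
\begin{equation}\label{eq:vfp}
\partial_tf+v\cdot\nabla_xf+(K\ast f)\cdot\nabla_vf=\triangle_vf,\qquad f|_{t=0}=f_\circ.
\end{equation}
The dependence that survives at finite $N$ is measured by the correlation functions $G_{N,m}$. If $F_{N,m}$ is the joint density of $m$ particles, they are defined recursively by
\begin{equation}\label{eq:correl}
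F_{N,m}(z_1,\ldots,z_m)=\sum_{\pi\vdash[m]}\prod_{B\in\pi}G_{N,\sharp B}(z_B),
\end{equation}
where $\pi$ runs over the partitions of $[m]=\{1,\ldots,m\}$. It takes $m-1$ interactions of strength $1/N$ to connect $m$ particles, so one expects
\begin{equation}\label{eq:scaling}
G_{N,m}=O(N^{1-m}).
\end{equation}
This ordering underlies Bogolyubov's expansion around mean field.

The bound~\eqref{eq:scaling} is known for smooth forces~\cite{D,BD} and, in the presence of diffusion, for bounded forces~\cite{HR,DJ}. For square-integrable forces deriving from an exponentially integrable potential, Duerinckx and Jabin~\cite{DJ} proved on a short time interval that $G_{N,m}=O(N^{-m/2})$ in a weighted $L^2$ space, and that $N^{m/2}G_{N,m}\rightharpoonup0$ for $m\ge3$. They left open whether more is true. Khoury and Jabin~\cite{KJ} then obtained the order $N^{-m/2}$ for linearized correlations without using diffusion, for short times and for forces whose regularity increases with $m$.

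The leading orders are by now understood for much stronger singularities. Propagation of chaos for Coulomb and Riesz forces with velocity diffusion is proved in~\cite{BJS,FW,JW,UT}, and fluctuation theorems for singular forces in~\cite{HZZ,DJ2,FCLT}. The limit of the likelihood ratio $F_{N,N}/f^{\otimes N}$ is studied in~\cite{DJ3}, where the diffusive three-dimensional Coulomb case is announced. These results concern the mean-field and central limit scales, whereas~\eqref{eq:scaling} is finer than the central limit scale $N^{-m/2}$ as soon as $m\ge3$. We are not aware of a previous proof of~\eqref{eq:scaling} to all orders for the system~\eqref{eq:sde} with an unbounded force.

\subsection{Main results}
A solution of~\eqref{eq:sde} on $[0,T]$ means a weak solution with $\int_0^T|K(X_i-X_j)|^2dt<\infty$ almost surely for $i\ne j$. Its law is unique, being given by Girsanov's formula. Let $\mathbf F_{N,m}$ be the joint law of $m$ trajectories on $[0,T]$, and define signed measures $\mathbf G_{N,m}$ from these laws as in~\eqref{eq:correl}. Then $\|G_{N,m}(t)\|_{L^1}\le\|\mathbf G_{N,m}\|_\TV$ for all $t\le T$. We write $\omega_\beta=e^{\beta|v|^2/2}$.

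\begin{theor}[Optimal estimates for all times]\label{th:main}
Let $T,\beta>0$, and suppose that~\eqref{eq:vfp} has a weak solution $f$, with values in probability densities, such that $K\ast f\in L^2(0,T;L^\infty(\T^d))$. Assume one of the following.
\begin{enumerate}[\rm(A)]
\item \emph{Square-integrable forces:} $K\in L^2(\T^d)^d$ and $f_\circ\in L^2(\omega_\beta)$. The initial law is $f_\circ^{\otimes N}$.
\smallskip
\item \emph{Coulomb and Riesz forces:} $d\in\{2,3\}$ and $K=-\nabla W$, where $W$ is even, is smooth away from $0$, tends to $+\infty$ at $0$, and satisfies
\[|\nabla W(x)|\le C|x|^{-\alpha}\qquad\text{for some }1\le\alpha<d-\tfrac12.\]
Moreover $\omega_\beta f_\circ\in L^\infty$, and the initial law is $f_\circ^{\otimes N}$ conditioned on $\min_{i\ne j}|x_i-x_j|>N^{-\nu}$, for some $\frac2d<\nu<\frac1{\alpha-1}$.
\end{enumerate}
Then any solution of~\eqref{eq:sde} on $[0,T]$ satisfies
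\[\|\mathbf G_{N,m}\|_\TV\le C_mN^{1-m}\qquad\text{for all }1\le m\le N,\]
with $C_m$ independent of $N$. In case~{\rm(B)} with $\alpha=1$, the conditioning can be omitted.
\end{theor}

The Coulomb force corresponds to $\alpha=d-1$. The conditioning in~(B) discards an event of probability $O(N^{2-\nu d})=o(1)$ and does not modify the dynamics. Solutions of~\eqref{eq:sde} exist in case~(B), and in case~(A) at least when $K$ derives from an even potential that is bounded below; see Section~\ref{sec:bounded}. The hypotheses of~\cite[Theorem~1.1]{DJ}, recalled in the next statement, imply~(A). In that setting the optimal order also holds in the norm used in~\cite{DJ}.

\begin{theor}[Optimal weighted $L^2$ estimates]\label{th:L2}
Let $K=-\nabla W\in L^2(\T^d)^d$, with $W$ even and bounded below, and assume for some $\beta>0$ that
\begin{equation}\label{eq:hypW}
\sup_x\int_{\T^d}\big(1+|K(x-y)|^2\big)e^{\beta W(y)}dy<\infty.
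\end{equation}
Suppose that~\eqref{eq:vfp} has a weak solution $f\in L^\infty(0,T;L^\infty_xL^2_v(\omega_\beta))$ with $W\ast f$ Lipschitz in $(t,x)$. Assume in addition that $\sup_xf_\circ(x,\cdot)\in L^2(\omega_\beta)$, and let the initial law be $f_\circ^{\otimes N}$. Then there are $T_*,\beta_*>0$ such that for all $2\le m\le N$ and $t\le T_*$,
\[\Big(\int_{\Xd^m}|G_{N,m}(t)|^2\omega_{\beta_*}^{\otimes m}\Big)^\frac12\le C_mN^{1-m}.\]
\end{theor}

The additional assumption exchanges the order of the norms $L^\infty_x$ and $L^2_v$ at time zero. It holds whenever $f_\circ$ is bounded by a Maxwellian. Evenness of $W$ is implicit in~\cite{DJ}, through the use of Gibbs weights.

The proof of Theorem~\ref{th:main} also bounds the non-Gaussian part of the fluctuations, for observables with no regularity.

\begin{cor}[Cumulants]\label{cor:cum}
In the setting of Theorem~\ref{th:main}, let $\varphi$ be a measurable function of a trajectory on $[0,T]$ with $|\varphi|\le1$. The $m$-th cumulant of $N^{-1/2}\sum_i\varphi(X_i,V_i)$ is at most $C_mN^{1-m/2}$ in absolute value.
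\end{cor}

\begin{rem}[Limitations]
We do not track the dependence of $C_m$ on $m$. We do not know whether Theorem~\ref{th:L2} holds up to time $T$, nor how to remove the conditioning in~(B) when $\alpha>1$. Its role is to exclude initial pairs whose potential energy would produce very fast particles.
\end{rem}

\subsection{Method of proof}
We split the force into a trigonometric polynomial and a small singular remainder. In Section~\ref{sec:cluster} the remainder is treated by a cluster expansion on path space. We use Penrose's tree identity~\cite{Pe} in its minimal spanning tree form~\cite{PY}, with edges ordered in time. As for hard spheres~\cite{BGSS}, smallness comes from translating clusters that have not yet met, and as in~\cite{DHM} only clusters of polylogarithmic size are kept. Interactions that close a loop stay inside a probability density, so they are never expanded.

In Section~\ref{sec:global} the smooth part is switched on with a parameter $\lambda\in[0,1]$. Girsanov estimates on short time slices, in the spirit of~\cite{Ja,HZZ}, and analytic continuation in $\lambda$ give bounds slightly better than $N^{-m/2}$. A flow equation of Polchinski type~\cite{Po} then improves them to $N^{1-m}$. The idea of improving rough correlation bounds by means of a hierarchy is taken from~\cite{DJ,BDM}.

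Section~\ref{sec:L2} proves Theorem~\ref{th:L2} by a separate argument. It starts from the bounds of~\cite{DJ} and the weights of~\cite{BJS}, and gains integrability along simultaneous translations of all particles.

\subsection*{Notation}
\begin{enumerate}[---]
\item Constants $C,c>0$ never depend on $N$. We write $\lesssim$ for $\le C\times$, and $O(N^{-\infty})$ for a quantity that is $O(N^{-j})$ for every $j$.
\item For a field $E$ on $[0,T]\times\T^d$ we set $\|E\|_{(t)}=\|E\|_{L^2(0,t;L^\infty)}$. We fix $\Lambda=1+\|K\ast f\|_{(T)}$.
\item Adding a constant, we always assume $W\ge0$.
\end{enumerate}

\section{Tools on path space}
Sections~2--4 take place in the setting of Theorem~\ref{th:main}.

\subsection{Reference measure}
We write the noise $\sqrt2B^i$ as a sum of two independent standard Brownian motions. A \emph{path} is thus a triple $\gamma=(x,v,w)$ with $w=(w',w'')\in C([0,T];\R^{2d})$, and it determines
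\[V(t)=v+w'(t)+w''(t),\qquad X(t)=x+\int_0^tV.\]
Let $Q$ be the law under which $x,v,w$ are independent, $x$ is uniform, $w$ is a Brownian motion, and $v$ has density $M$. We take $M\propto e^{-|v|}$ in case~(A) and $M\propto1/\omega_\beta$ in case~(B). For an adapted, possibly complex, drift $b$ acting on one or several paths, put
\[\mathcal E(b)=\exp\Big(\int_0^Tb\cdot dw-\frac12\int_0^Tb\cdot b\,dt\Big).\]
Set $\phi=f_\circ(x,v)/M(v)$ and $\phi_t=\E_Q[\phi^2\,|\,X(t),V(t)]^{1/2}$. Then
\begin{equation}\label{eq:phi}
\|\phi_t\|_{L^p(Q)}\lesssim t^{-1/8},
\end{equation}
with $p=\infty$ in case~(B), and for some $p>2$ in case~(A). Indeed, in case~(A) we have $\phi_t^2=g_t/M_t$, where $g_t,M_t$ are the force-free evolutions of $f_\circ^2/M$ and $M$. The explicit Gaussian kernel gives $M_t\gtrsim M$, $\|g_t\|_{L^\infty}\lesssim t^{-2d}$ and $\int g_te^{|v|}\lesssim1$. Hence $\E_Q\phi_t^p=\int g_t^{p/2}M_t^{1-p/2}\lesssim t^{-d(p-2)}$ for $2<p\le4$, and we take $p$ close to $2$.

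\subsection{Splitting the force}
Let $r=2$ in case~(A). In case~(B), fix $r\in(1,2)$ with $\alpha<\frac12+\frac{d-1}r$. Define the norm
\[[k]=\sup_{I,y}\ |I|^{-\frac12}\big(1+\operatorname{length}(y)\big)^{-\frac1r}\bigg\|\Big(\int_I|k(a+y(t))|^2dt\Big)^\frac12\bigg\|_{L^r(\T^d,da)},\]
where $I\subset[0,T]$ is an interval and $y$ is a $C^1$ curve. Then $\|k\|_{L^r}\le[k]\le\|k\|_{L^2}$. For $r=2$, the norm in $a$ equals $|I|^{1/2}\|k\|_{L^2}$ whatever the curve.

For $k=\one_{|x|\le s}$, the function of $a$ above has $L^2$ norm at most $C|I|^{1/2}s^{d/2}$, and its support has measure at most $Cs^{d-1}(1+\operatorname{length}(y))$. H\"older's inequality gives $[\one_{|x|\le s}]\lesssim s^{\frac12+\frac{d-1}r}$. Summing over dyadic shells, we find $[K\one_{|x|\le s}]\to0$ as $s\downarrow0$ in case~(B).

In both cases, given $\e\in(0,1)$, we can therefore choose a real trigonometric polynomial $K^\flat$ with
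\[[K-K^\flat]\le\e/4,\qquad K^\flat(0)=0.\]
The second condition can be imposed because evaluation at $0$ is not continuous in $L^2$.

Fix $q\in(1,2]$ close to $1$ and $\delta>0$ small, and put $\frac1\varrho=\frac1q-\frac1p$ and $\vartheta=\frac{1-\delta}\varrho$. We can arrange that
\begin{equation}\label{eq:exponents}
r\vartheta>1,\qquad\text{and in case (B) also}\quad\nu(d-1)\vartheta>1.
\end{equation}
In particular $\varrho<r$, so~\eqref{eq:phi} yields $\|\phi\,\psi(X(t))\|_{L^q(Q)}\lesssim t^{-1/8}\|\psi\|_{L^r}$.

Let $f^E(t)$ be the law of one particle started from $f_\circ$ in a given field $E$. On the ball $\|E\|_{(T)}\le\Lambda$, the Girsanov exponential is a bounded Lipschitz function of $E$ with values in $L^{q'}(Q)$. For $E,E'$ in this ball we deduce
\begin{equation}\label{eq:one}
\Big|\int\psi f^E(t)\Big|\lesssim t^{-\frac18}\|\psi\|_{L^r},\qquad\Big|\int\psi(f^E-f^{E'})(t)\Big|\lesssim t^{-\frac18}\|\psi\|_{L^r}\|E-E'\|_{(t)},
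\end{equation}
for functions $\psi$ of position. By the superposition principle~\cite{Tr}, $f=f^{K\ast f}$.

\subsection{Reduction to bounded forces}\label{sec:bounded}
In case~(A), let $K^R=K\one_{|K|\le R}$. In case~(B), let $K^R=-\nabla W^R$ with $W^R=\chi_R(W)$, where $\chi_R$ is smooth, equals the identity on $[0,R]$, is constant on $[2R,\infty)$, and has $0\le\chi_R'\le1$. As $R\uparrow\infty$ we have $[K-K^R]\to0$.

For fixed $N$, the Girsanov density for $K^R$ converges in probability to that for $K$; in case~(B) this is because free trajectories almost surely do not meet. If~\eqref{eq:sde} has a solution, the limit has mean one, and the laws converge in total variation by Scheff\'e's lemma. It is thus enough to prove Theorem~\ref{th:main} for the particles driven by $K^R$, with constants independent of $R$. We take $R$ so large that
\[K^\sharp:=K^R-K^\flat\qquad\text{satisfies}\qquad[K^\sharp]\le\e/2.\]

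We also justify the existence statements of the introduction. Set
\begin{equation}\label{eq:energy}
\Hc_m=\frac12\sum_{i\le m}|v_i|^2+\frac1N\sum_{i<j\le m}W(x_i-x_j).
\end{equation}
In case~(B), $\Hc_N-dNt$ is a local martingale bounded below, which rules out collisions and explosion. In case~(A) with an even $W\ge0$, mollify $W$. The same martingale shows that $\sup_t|V_i|$ is tight along the approximation. The part of the law issued from $\{f_\circ^{\otimes N}\le A\}$ has density at most $A$ at all times, by the maximum principle. Hence the time integrals of the squared forces are tight too. This makes the Girsanov densities uniformly integrable, so their limit has mean one.

\section{Cluster expansion for small forces}\label{sec:cluster}
In this section we fix a field $E$ with $\|E\|_{(T)}\le\Lambda$, and $\lambda\in[0,1]$ such that
\[k:=(K^\sharp,\lambda K^\flat):\T^d\to\R^{2d}\qquad\text{satisfies}\qquad[k]\le\e.\]
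We study the law $P$ of $N$ paths, with the initial law of Theorem~\ref{th:main}, in which $w_i$ has drift
\begin{equation}\label{eq:drift}
\big(0,E(t,X_i)\big)+\frac1N\sum_{j:j\ne i}k(X_i-X_j).
\end{equation}
\emph{Constants in this section do not depend on $\e,K^\flat,R,E,\lambda$.} We take $N$ large, depending on $\e$ and $K^\flat$, and set $L=\lceil\log^5N\rceil$.

Let $\mu_N=\frac1N\sum_i\delta_{\gamma_i}$. Its $m$-th cumulant $\kappa_m$ is the signed measure on $m$-tuples of paths obtained from the moments $\E\mu_N^{\otimes m}$ as in~\eqref{eq:correl}. For a $C^1$ vector field $h$ we set
\[I_h(\gamma)=\int_0^Th(t,X(t))\cdot d\bar w(t),\qquad\bar w(t)=w''(t)-\int_0^tE(s,X(s))\,ds.\]
This is defined for every path by integration by parts. Besides total variation, we use the larger norm
\[\|\kappa\|_*=\sup_{|h_1|,\ldots,|h_m|\le1}\int\prod_{j=1}^m\big(1+|I_{h_j}(\gamma_j)|\big)\,d|\kappa|.\]
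Both norms are multiplicative under tensor products.

\begin{prop}[Small forces]\label{prop:small}
If $\e$ is small enough, the following hold under $P$.
\begin{enumerate}[\rm(i)]
\item $\|\kappa_m\|_\TV\le C_mN^{1-m}$ for all $m$. If $\lambda=0$, then also $\|\kappa_m\|_*\le C_mN^{1-m}$.
\item $\E\langle\varphi,\mu_N-\kappa_1\rangle^{2j}\le(Cj/N)^j$ for real $\varphi$ with $|\varphi|\le1$ and $1\le j\le\log^3N$.
\item $|\E\psi(X_1(t))-\int\psi f^E(t)|\le C\e t^{-1/8}\|\psi\|_{L^r}+o(1)\|\psi\|_{L^\infty}$ as $N\uparrow\infty$, with a uniform $o(1)$.
\end{enumerate}
\end{prop}

\subsection{Tree representation}
In case~(B), let $\sigma_{ij}$ be the first time in $[0,T]$ at which $|X_i-X_j|\le N^{-\nu}$, and $\infty$ if there is none. In case~(A), let $\sigma_{ij}=\infty$. For $A\subset[N]$, let $b^A$ be the drift~\eqref{eq:drift} with $i,j$ restricted to $A$, the factor $1/N$ being unchanged. Define $Z_A$ and its connected parts $U_B$ by
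\[Z_A=\Big(\prod_{\{i,j\}\subset A}\one_{\sigma_{ij}>0}\Big)\phi^{\otimes A}\mathcal E(b^A)=\sum_{\pi\vdash A}\prod_{B\in\pi}U_B.\]
Integrals of these functions are taken against products of $Q$. The density of $P$ is $Z_{[N]}/\int Z_{[N]}$, and $\int Z_A=1-o(1)$ uniformly in $A$.

We cut the interaction of each pair $\{i,j\}$ into consecutive periods, and represent each period by an edge $e$ between $i$ and $j$, with starting time $\tau_e$. Let $b_{ij}(t)$ be the drift whose only nonzero components are $k(X_i-X_j)$ on particle $i$ and $k(X_j-X_i)$ on particle $j$. Put $t_l=2^{-l}T$.
\begin{enumerate}[---]
\item An \emph{ordinary edge} has a label $(l,u)$, with integers $l\ge1$ and $u\ge0$. Set
\[\theta_e=\e t_l^{1/2}2^u,\qquad\varpi_e=2^{-ru}.\]
Its period is the set of $t\in[t_l,2t_l\wedge\sigma_{ij})$ for which $(\int_{t_l}^t|b_{ij}|^2)^{1/2}$ lies in $[\theta_e/2,\theta_e)$ if $u\ge1$, or in $[0,\theta_e)$ if $u=0$.
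\item In case~(B) there is also a \emph{contact edge}, with period $[\sigma_{ij},T]$. For it we set $\theta_e=N$ and $\varpi_e=N^{-\nu(d-1)}$.
\end{enumerate}
We put $\tau_e=\infty$ if the period is empty. Each $\tau_e$ is a stopping time. Let $b_e$ be $b_{ij}$ restricted to the period of $e$, except that $b_e=0$ if $\tau_e=0$. For ordinary edges, $\int|b_e|^2\le\theta_e^2$.

We may keep only the labels with $l\le\bar l$, and let $\bar l\uparrow\infty$ in Lemmas~\ref{lem:U} and~\ref{lem:large} by Fatou's lemma. As $k$ is bounded, there are then finitely many relevant edges.

Consider the particles in $[n]$, and let $b^E$ be the external part of their drift. For complex variables $s=(s_e)$ define the entire function
\[Z(s)=\prod_e(1-s_e\one_{\tau_e=0})\ \phi^{\otimes n}\,\mathcal E\Big(b^E+\frac1N\sum_es_eb_e\Big).\]
Let $\Delta_e$ be the difference between the values at $s_e=1$ and $s_e=0$, and let $\Delta_g=\prod_{e\in g}\Delta_e$ for a set of edges $g$. Then $Z_{[n]}=\sum_g\Delta_gZ(0)$, where the argument gives the value of the variables outside $g$. Each term factorizes over the components of $g$, so $U_{[n]}$ is the same sum restricted to connected $g$.

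Order the edges by $\tau_e$, breaking ties by a fixed rule. For a spanning tree $\Tr$, let $\Tr^+$ be the set of edges $e\notin\Tr$ that come after all edges of the path in $\Tr$ joining the endpoints of $e$. The connected graphs with minimal spanning tree $\Tr$ are exactly those with $\Tr\subset g\subset\Tr\cup\Tr^+$. This gives Penrose's identity
\begin{equation}\label{eq:penrose}
U_{[n]}=\sum_\Tr\Delta_\Tr Z(\one_{\Tr^+}).
\end{equation}
The term indexed by $\Tr$ vanishes outside the event $\Ac_\Tr=\{\tau_e\le T\text{ for all }e\in\Tr\}$. Whether $e\in\Tr^+$ is known at time $\tau_e$. The indicator of this event can therefore be moved inside the stochastic integral of $b_e$, and the drift
\[b^{\Tr,s}=\frac1N\sum_{e\in\Tr}s_eb_e+\frac1N\sum_{e\in\Tr^+}b_e\]
is adapted.

Let $d_i$ be the degree of $i$ in $\Tr$, and let $\rho_e=N/(\theta_e\sqrt{d_id_j})$ for $e\in\Tr$ with endpoints $i,j$. Call $e$ \emph{weak} if $\rho_e\ge2$. Contact edges are never weak. For weak edges we use Cauchy's formula,
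\[\Phi(1)-\Phi(0)=\frac1{2\pi i}\oint_{|s|=\rho_e}\frac{\Phi(s)}{s(s-1)}\,ds,\]
and for the other edges we keep the two terms of $\Delta_e$. Either way, $\Delta_e$ is integration against a measure of total variation at most $4/\rho_e$. If $|s_e|\le\rho_e$, the Cauchy--Schwarz inequality at each vertex gives
\begin{equation}\label{eq:weak}
\int_0^T\Big|\frac1N\sum_{e\text{ weak}}s_eb_e\Big|^2dt\le n.
\end{equation}
Since $|\mathcal E(b)|=\mathcal E(\operatorname{Re}b)\exp(\frac12\int|\operatorname{Im}b|^2)$, we obtain
\begin{equation}\label{eq:tree}
|U_{[n]}|\le e^{n/2}\sum_\Tr\one_{\Ac_\Tr}\int\phi^{\otimes n}\mathcal E(b^E+b^{\Tr,s})\,\mathfrak m_\Tr(ds),\qquad|\mathfrak m_\Tr|\le\prod_id_i^{d_i/2}\prod_{e\in\Tr}\frac{4\theta_e}N.
\end{equation}
Here $\mathfrak m_\Tr$ is a deterministic positive measure. It is carried by real vectors $s$ with $|s_e|\le\rho_e$ on weak edges and $s_e\in\{0,1\}$ on the others.

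\subsection{Probability of a tree}
Fix such a pair $(\Tr,s)$, and let $\tilde P=\mathcal E(b^{\Tr,s})Q^{\otimes n}$, with expectation $\tilde\E$.

\begin{lem}\label{lem:prob}
For $n\le2L$, we have $\tilde P(\Ac_\Tr)\le C^n\prod_id_i^{d_i/2}\prod_{e\in\Tr}\varpi_e^{1-\delta}$.
\end{lem}

\begin{proof}
We split the proof into two steps.

\medskip\noindent
{\bf Step~1:} Case~(A).\\
For $e\in\Tr$ with endpoints $i<j$, let $a_e=x_i-x_j$. Under $Q^{\otimes n}$ the variables $x_1$ and $(a_e)_{e\in\Tr}$ are independent, uniform, and independent of $(v,w)$. Let $S_e(t)\subset\T^d$ be the set of values of $a_e$ for which $\tau_e\le t$. It increases with $t$ and depends only on $v$ and $w|_{[0,t]}$. By Markov's inequality and $[k]\le\e$,
\[|S_e(t)|\le p_e:=1\wedge C\varpi_e.\]
Let $\mathcal G_t$ be generated by $v$, by $w|_{[0,t]}$, and by the values of those $a_e$ for which $\tau_e\le t$. The drift $b^{\Tr,s}$ is adapted to this smaller filtration. Indeed, at time $t$ it only couples particles joined by tree edges that have already started, and their relative positions are $\mathcal G_t$-measurable.

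Put $Y_e=1$ if $p_e=1$, and otherwise
\[Y_e(t)=1-\frac{1-p_e}{1-|S_e(t)|}\one_{a_e\notin S_e(t)}\ \in[0,1].\]
Under $Q^{\otimes n}$, conditionally on $(v,w)$, these are independent martingales with means $p_e$. Their product $Y$ is therefore a $\mathcal G$-martingale, and it has finite variation. The density process of $\tilde P$ is a continuous $\mathcal G$-martingale, so its product with $Y$ is a nonnegative local martingale. As $Y(T)=1$ on $\Ac_\Tr$, we conclude that $\tilde P(\Ac_\Tr)\le\prod_ep_e$.

\medskip\noindent
{\bf Step~2:} Case~(B).\\
Let $\ell_i(t)=1+\int_0^t|V_i|$. We now have $|S_e(t)|\le C\varpi_e\ell_i(t)\ell_j(t)$. For ordinary edges this follows from $[k]\le\e$, and for contact edges it is the volume of a tube. Given integers $\bar\ell_i$, stop the martingales of Step~1 when some $\ell_i$ exceeds $\bar\ell_i$. This yields
\begin{equation}\label{eq:budget}
\tilde P\big(\Ac_\Tr\cap\{\ell_i(T)\le\bar\ell_i\text{ for all }i\}\big)\le C^n\prod_{e\in\Tr}\varpi_e\prod_i\bar\ell_i^{\,d_i}.
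\end{equation}
To control the velocities, write their equation under $\tilde P$ as
\[dV_i=-\frac1N\sum_{j}c_{ij}(t)\nabla W^R(X_i-X_j)\,dt+\xi_i\,dt+\sqrt2\,d\tilde B^i.\]
Here $\xi$ collects the weak tree edges and the remaining contributions of $K^\flat$. By~\eqref{eq:weak} and $n\|K^\flat\|_{L^\infty}\le N$, we have $\int|\xi|^2\le Cn$.

By definition of $\Tr^+$, each $c_{ij}=c_{ji}\in\{0,1\}$ is nondecreasing in time. It can only jump while $|X_i-X_j|\ge N^{-\nu}$, and there $W^R\le W\le N^{1-c}$ because $\nu(\alpha-1)<1$. As $n\le2L$, the jumps of
\[\Hc=\frac12\sum_i|V_i|^2+\frac1N\sum_{i<j}c_{ij}W^R(X_i-X_j)\]
add up to at most $1$. Let $\beta_t$ solve $\dot\beta_t=-4\beta_t^2$ with $\beta_0=\beta/2$. Between jumps, the It\^o drift of $e^{\beta_t\Hc}$, divided by $e^{\beta_t\Hc}$, is
\[-4\beta_t^2\Hc+\beta_t(dn+V\cdot\xi)+\beta_t^2|V|^2\le\beta_0dn+\tfrac14|\xi|^2.\]
Hence $\tilde\E e^{\beta_t\Hc}\le C^n$, and Jensen's inequality in time gives $\tilde\E\exp(c\sum_i\ell_i(T)^2)\le C^n$.

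Decompose $\Ac_\Tr$ according to the values $\bar\ell_i=\lceil\ell_i(T)\rceil$. Bound the probability of each piece by~\eqref{eq:budget} to the power $1-\delta$, times $(C^ne^{-c\sum_i\bar\ell_i^2})^\delta$. Since $\sum_{\ell\ge1}\ell^{j}e^{-c\delta\ell^2}\le C^jj^{j/2}$ for $j\ge1$, the lemma follows.
\end{proof}

\subsection{Estimates on clusters}
\begin{lem}\label{lem:U}
For $2\le n\le2L$, $t\in(0,T]$ and $\Wc=1$,
\[\int|U_{[n]}|\,|\psi(X_1(t))|\,\Wc\le t^{-\frac18}\|\psi\|_{L^r}\,n!\Big(\frac{C\e}N\Big)^{n-1}.\]
If $\lambda=0$, the same holds for $\Wc=\exp\sum_i|I_h(\gamma_i)|$ with $|h|\le1$. These bounds remain true when $|U_{[n]}|$ is replaced by its majorant in~\eqref{eq:tree}.
\end{lem}

\begin{proof}
Write $\mathcal E(b^E+b^{\Tr,s})=\mathcal E(b^{\Tr,s})D$. Then $D$ is the Girsanov exponential of $b^E$ under $\tilde P$, so $\|D\|_{L^{2q'}(\tilde P)}\le C^n$. The same bound holds for $\Wc$, because for $\lambda=0$ the $w_i''$ are still Brownian motions under $\tilde P$. By H\"older's inequality, it remains to estimate the $L^q(\tilde P)$ norm of $\one_{\Ac_\Tr}\psi(X_1(t))\phi^{\otimes n}$.

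In case~(B), $\phi$ is bounded. In case~(A), let $t^i$ be the least $t_l$ among the labels of tree edges at $i$, and replace $t^1$ by $t^1\wedge t$. An edge at $i$ with $t_l<t^i$ and a nonempty period precedes all tree edges at $i$, so it does not belong to $\Tr^+$. Hence $\mathcal E(b^{\Tr,s})\one_{\Ac_\Tr}\psi(X_1(t))$ depends on particle $i$ only through its state at time $t^i$ and its later increments. By the Markov property under $Q$, we may replace the $i$-th factor $\phi$ by $\phi_{t^i}$.

Under $\tilde P$, particle $i$ has no drift before $t^i$. The states at the times $t^i$ are thus independent and have their free laws. By~\eqref{eq:phi}, the product of the $\phi_{t^i}$ has $L^p(\tilde P)$ norm at most $C^nt^{-1/8}\prod_{e\in\Tr}t_{l(e)}^{-1/4}$. In case~(B) the same bound holds for $\phi^{\otimes n}$, with no factor for contact edges.

Next, neither $\Ac_\Tr$ nor the density of $\tilde P$ changes when all particles are translated together. So $X_1(t)$ is uniform and independent of $\Ac_\Tr$ under $\tilde P$. By Lemma~\ref{lem:prob},
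\[\|\one_{\Ac_\Tr}\psi(X_1(t))\|_{L^\varrho(\tilde P)}\le C^n\|\psi\|_{L^r}\prod_id_i^{d_i/2}\prod_{e\in\Tr}\varpi_e^\vartheta.\]
We insert these bounds in~\eqref{eq:tree}. By~\eqref{eq:exponents}, the sum over all edges between two given vertices contributes at most
\[\frac{4\e}N\sum_{l,u}t_l^{1/4}2^{u(1-r\vartheta)}+4N^{-\nu(d-1)\vartheta}\le\frac{C\e}N,\]
the second term being present only in case~(B). Finally, there are $(n-2)!/\prod_i(d_i-1)!$ trees on $[n]$ with given degrees, and at most $4^n$ degree sequences. The sum of $\prod_id_i^{d_i}$ over trees is therefore at most $C^nn!$.
\end{proof}

Lemma~\ref{lem:prob} does not cover large clusters, but these can be discarded altogether. Let $\hat Z_A$ be the sum of $\prod_{B\in\pi}U_B$ over the partitions of $A$ whose blocks have at most $L$ elements.

\begin{lem}\label{lem:large}
If $\e$ is small enough, then $\int|Z_A-\hat Z_A|\le e^{-L}$ for all $A\subset[N]$.
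\end{lem}

\begin{proof}
The difference is the sum of $\Delta_gZ(0)$ over the graphs $g$ on $A$ having a component larger than $L$. Insert the edges of $g$ one by one in their order. Call a set $B$ \emph{critical} if $\sharp B>L$ and $B$ is formed at some step by merging two components of size at most $L$. Critical sets are pairwise disjoint and have size at most $2L$. The graphs in our sum are those having a critical set, and the indicator of this property is $-\sum_{\mathcal B}(-1)^{\sharp\mathcal B}$, where $\mathcal B$ runs over nonempty families of critical sets.

Fix $\mathcal B$ and the minimal spanning trees $\Tr_B$ of its members. Given the paths, either no graph corresponds to these data, or the corresponding graphs are described as follows. For each $B\in\mathcal B$, they contain $\Tr_B$, their other edges within $B$ belong to $\Tr_B^+$, and their edges with exactly one endpoint in $B$ come after all edges of $\Tr_B$. There is no other constraint. As in~\eqref{eq:penrose}, the sum over these graphs is $\prod_B\Delta_{\Tr_B}Z$, with the permitted variables set to $1$ and the forbidden ones to $0$.

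Whether an edge $e$ is permitted is known at time $\tau_e$. The derivation of~\eqref{eq:tree} therefore applies, with the measure $\bigotimes_Be^{\sharp B/2}\mathfrak m_{\Tr_B}$. We are left with the probability of $\bigcap_B\Ac_{\Tr_B}$ under a law with independent initial data. Under this law, until the time $\max_{e\in\Tr_B}\tau_e$, the group $B$ has the same drift $b^E+b^{\Tr_B,s}$ as if it were isolated.

This probability is the product of the probabilities for the isolated groups. To see this, consider the conditional probability of $\Ac_{\Tr_B}$ given the past, for the isolated group $B$. It is a bounded stochastic integral against the noise of $B$, and is constant after $\max_{e\in\Tr_B}\tau_e$. It thus remains a martingale under the joint law. For different $B$ these martingales have zero covariation and independent initial values, which proves the claim.

By Lemma~\ref{lem:U} with $\psi=1$ and $t=T$, we conclude that
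\[\int|Z_A-\hat Z_A|\le\exp\bigg(\sum_{L<n\le2L}\binom Nnn!\Big(\frac{C\e}N\Big)^{n-1}\bigg)-1\le e^{-L}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
We use the following case of the Koteck\'y--Preiss criterion~\cite{KP}. Suppose that weights $y_B$, indexed by subsets of $[N]$, satisfy $\sum_{B\ni i}|y_B|e^{\sharp B}\le1$ for all $i$. Let $\Xi(y)$ be the sum of $\prod y_B$ over families of disjoint sets. Then the Taylor series of $\log\Xi$ converges absolutely, and the absolute values of its terms sum to at most $N$. The statement extends at once to weights in a commutative Banach algebra.

We work with formal series $\sum_m\frac1{m!}\langle\varphi^{\otimes m},\alpha_m\rangle$ whose coefficients are symmetric measures, with norm $\sum_m\frac{c_0^m}{m!}\|\alpha_m\|$. Here $\|\cdot\|$ is the total variation, or $\|\cdot\|_*$ if $\lambda=0$. Let $u_n=\int U_{[n]}\exp\sum_{i\le n}\varphi(\gamma_i)$. Note that
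\[\prod_{j=1}^m\sum_{i=1}^n\big(1+|I_{h_j}(\gamma_i)|\big)\le m!\,e^n\,\frac1m\sum_{j=1}^m\exp\sum_{i=1}^n|I_{h_j}(\gamma_i)|.\]
For $c_0$ small we thus have $\|u_1-1\|\le\frac12$, and $\|u_n\|\le n!(C\e/N)^{n-1}$ for $2\le n\le L$ by Lemma~\ref{lem:U}. Now
\[\int\hat Z_{[N]}e^{N\langle\varphi,\mu_N\rangle}=u_1^N\,\Xi(y),\qquad y_B=u_{\sharp B}\,u_1^{-\sharp B}\one_{2\le\sharp B\le L}.\]
For small $\e$ the criterion applies, and the logarithm of this series has norm at most $2N$. The cumulants $\hat\kappa_m$ of $\mu_N$ under the signed density $\hat Z_{[N]}/\int\hat Z_{[N]}$ therefore satisfy
\begin{equation}\label{eq:hatkappa}
\|\hat\kappa_m\|\le m!\,C^mN^{1-m}.
\end{equation}

By Lemma~\ref{lem:large}, $\|\kappa_m-\hat\kappa_m\|_\TV\le C_me^{-L}$, which gives~(i) in total variation. For $\|\cdot\|_*$, this comparison handles the region where all the weights are at most $N$. The complement contributes $O(N^{-\infty})$, since $|\kappa_m|$ is dominated by a finite sum of products of moment measures of $\mu_N$, under which $I_h$ has bounded moments of all orders.

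By~\eqref{eq:hatkappa}, the signed expectation of $e^{zN\langle\varphi,\mu_N-\hat\kappa_1\rangle}$ has modulus at most $e^{CN|z|^2}$ for complex $|z|\le c$. Cauchy's estimate on $|z|=\sqrt{j/N}$ gives~(ii) for the signed density. Returning to $P$ costs $C^je^{-L}\le N^{-j}$.

For~(iii), isolate the block containing particle $1$:
\[\int\hat Z_{[N]}\psi(X_1(t))=\sum_{n=1}^L\binom{N-1}{n-1}\Big(\int U_{[n]}\psi(X_1(t))\Big)\int\hat Z_{[N-n]}.\]
The last factor is $1+o(1)$ by Lemma~\ref{lem:large}. The term $n=1$ gives $\int\psi f^E(t)$, and Lemma~\ref{lem:U} bounds the others.
\end{proof}

\section{Correlation estimates for all times}\label{sec:global}
In this section we prove Theorem~\ref{th:main} and Corollary~\ref{cor:cum}, in six steps.

\medskip\noindent
{\bf Step~1:} A self-consistent field.\\
For a bounded field $E$, let $F^E(t)$ be the one-particle law for the drift~\eqref{eq:drift} with $\lambda=0$. For fixed $N$, Girsanov's theorem and Pinsker's inequality give $\|F^E(t)-F^{E'}(t)\|_\TV\le C_N\|E-E'\|_{(t)}$. Picard iteration thus yields a field with
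\begin{equation}\label{eq:fixed}
E=K^\flat\ast F^E.
\end{equation}
It is bounded by $\|K^\flat\|_{L^\infty}$, and it is $C^1$ because velocities are integrable. With $\bar E=K\ast f$, write
\[E-\bar E=K^\flat\ast(F^E-f^E)+(K^\flat-K)\ast f^E+K\ast(f^E-f^{\bar E}).\]
As long as $\|E\|_{(t)}\le\Lambda$, we may apply Proposition~\ref{prop:small}(iii) and~\eqref{eq:one} to $E\one_{[0,t]}$. For large $N$ this gives
\[\|(E-\bar E)(t)\|_{L^\infty}\le Ct^{-1/8}\big(\e+\|E-\bar E\|_{(t)}\big),\]
with $C$ independent of $\e$ and $K^\flat$. By Gr\"onwall's inequality, $\|E-\bar E\|_{(t)}\le C\e$. For small $\e$, a continuity argument shows $\|E\|_{(T)}\le\Lambda$.

We now fix $\e$ and $K^\flat$, and allow constants to depend on them. The process $\bar w$ and the norm $\|\cdot\|_*$ refer to this field $E$.

For real $\lambda$, let $P_\lambda$ be the law with kernel $(K^\sharp,\lambda K^\flat)$ and external field $(1-\lambda)E$, and let $\kappa_m(\lambda)$ be the cumulants of $\mu_N$ under it. Under $P_1$, the particles solve~\eqref{eq:sde} with force $K^R$. Proposition~\ref{prop:small} applies for $\lambda$ in some fixed interval $[0,\lambda_0]$.

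For a path $\gamma'$ with position $X'$, put $h_{\gamma'}(t,x)=K^\flat(x-X'(t))-E(t,x)$, and define
\[\zeta(\gamma,\gamma')=I_{h_{\gamma'}}(\gamma),\qquad\chi(\gamma,\gamma',\gamma'')=\int_0^T(h_{\gamma'}\cdot h_{\gamma''})(t,X(t))\,dt.\]
Since $K^\flat(0)=0$, passing from $P_0$ to $P_\lambda$ adds the drift $\lambda H(t,X_i)$ to $w_i''$, where $H=\int h_{\gamma'}\,\mu_N(d\gamma')$. The $\bar w_i$ are Brownian motions under $P_0$, so
\begin{equation}\label{eq:Dlambda}
D_\lambda:=\frac{dP_\lambda}{dP_0}=e^{\lambda\mathcal M-\frac12\lambda^2\Vc},\qquad\mathcal M=N\langle\zeta,\mu_N^{\otimes2}\rangle,\qquad\Vc=N\langle\chi,\mu_N^{\otimes3}\rangle=\sum_i\int_0^T|H(t,X_i)|^2dt.
\end{equation}
We record two properties of these kernels.
\begin{enumerate}[(a)]
\item \emph{Centering.} The kernel $\zeta$ has mean zero against $\kappa_1(0)$ in each variable, and $\chi$ has mean zero in each of its last two variables. For the first variable of $\zeta$ this is the martingale property, and for the others it is~\eqref{eq:fixed}.
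\item \emph{Tails.} The kernel $\chi$ is bounded. If $\Psi$ is a product of a fixed number of factors $1+|I_h(\gamma_i)|$ with $|h|\le1$ and $|\zeta(\gamma_i,\gamma_j)|$, then for every $\eta>0$ and $\lambda\in[0,1]$,
\[\int\Psi\,d|\kappa_m(\lambda)|\le N^\eta\|\kappa_m(\lambda)\|_\TV+O(N^{-\infty}).\]
Indeed, $|\kappa_m|$ is dominated by $C_m$ times a mixture of laws of paths taken from independent copies of $P_\lambda$. Under these laws each $\bar w$ is a Brownian motion with bounded drift, so all moments of $\Psi$ are bounded.
\end{enumerate}

\medskip\noindent
{\bf Step~2:} Proof that for $\lambda\in[-2,2]$,
\begin{equation}\label{eq:tail}
P_\lambda(\Vc>x)\le Ce^{-cx}\qquad\text{for }0\le x\le\log^2N.
\end{equation}
Let $\Vc_J$ be the contribution of a time interval $J$ to $\Vc$. The field $H$ has finitely many Fourier modes, each centered under $P_0$. By Proposition~\ref{prop:small}(ii), $\|\Vc_J\|_{L^j(P_0)}\le Cj|J|$ for $j\le\log^3N$. Taking $j=\lceil x\rceil$, we can cut $[0,T]$ into a fixed number $n_0$ of consecutive intervals $J_i$ such that
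\[P_0(\Vc_{J_i}\ge x)\le e^{-10x}\qquad\text{for }1\le x\le\tfrac12\log^3N.\]
Let $x_i=2^ix$. If $\Vc\ge2^{n_0+1}x$, there is a first index $i$ with $\Vc_{J_i}\ge x_i$. The event that a given $i$ is this first index is determined by the time at which the running integral defining $\Vc$ reaches $2x_i$. The density process stopped at that time has second moment at most $e^{8x_i}$. By the Cauchy--Schwarz inequality, the event has $P_\lambda$-probability at most $e^{4x_i-5x_i}$. Summing over $i$ proves~\eqref{eq:tail}.

\medskip\noindent
{\bf Step~3:} Proof that $a_m(\lambda):=N^{m-1}\|\kappa_m(\lambda)\|_*$ satisfies, for some $g\in(0,\frac12)$ and all $\lambda\in[0,1]$,
\begin{equation}\label{eq:rough}
\|\kappa_1(\lambda)-\kappa_1(0)\|_*\lesssim N^{-\frac12},\qquad a_m(\lambda)\lesssim_mN^{g(m-2)}\quad\text{for }m\ge2.
\end{equation}
Let $\mathcal O=\{\Vc\le\log^2N\}$, and extend $D_\lambda$ to complex $\lambda=\lambda'+i\lambda''$ by~\eqref{eq:Dlambda}. For $s>1$,
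\[|D_\lambda|^s=D_{s\lambda'}\exp\Big(\tfrac s2\big((s-1)\lambda'^2+\lambda''^2\big)\Vc\Big).\]
By~\eqref{eq:tail}, there are $s>1$ and an open rectangle $\mathcal R\supset[0,1]$, independent of $N$, such that $\one_{\mathcal O}D_\lambda$ is bounded in $L^s(P_0)$ for $\lambda\in\mathcal R$.

Put $\bar\mu=\mu_N-\kappa_1(0)$. By Proposition~\ref{prop:small}(i), $\|\E_0\bar\mu^{\otimes n}\|_*\lesssim_nN^{-n/2}$ for all $n$. If $\Phi$ is real and $|\Phi|\le\prod_i(1+|I_{h_i}(\gamma_i)|)$ with $|h_i|\le1$, it follows that
\[\E_0\langle\Phi,\bar\mu^{\otimes m}\rangle^{2j}=\big\langle\Phi^{\otimes2j},\E_0\bar\mu^{\otimes2jm}\big\rangle\lesssim_{j,m}N^{-jm}.\]
By H\"older's inequality, the holomorphic function $\lambda\mapsto\E_0[\one_{\mathcal O}D_\lambda\bar\mu^{\otimes m}]$ is $O(N^{-m/2})$ on $\mathcal R$ in the norm $\|\cdot\|_*$. On $[0,1]$ it differs from $\E_\lambda\bar\mu^{\otimes m}$ by $O(N^{-\infty})$, by~\eqref{eq:tail}. This proves the first bound in~\eqref{eq:rough}, and the second one for $m=2$.

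For $m\ge3$, insert these holomorphic functions into the polynomial that expresses the $m$-th cumulant through moments. The result is $O(N^{-m/2})$ on $\mathcal R$, and equals $\kappa_m(\lambda)+O(N^{-\infty})$ on $[0,1]$. On $[0,\lambda_0]$ it is therefore $O(N^{1-m})$ in total variation. Apply the two-constants theorem in $\mathcal R\setminus[0,\lambda_0]$ to its pairing with a bounded function. We obtain
\[\|\kappa_m(\lambda)\|_\TV\lesssim_mN^{-(1-\theta)\frac m2-\theta(m-1)},\qquad\lambda\in[0,1],\]
where $\theta\in(0,1)$ is a lower bound on $[0,1]$ for the harmonic measure of the slit. By~(b), the claim follows with $g=\frac12-\frac\theta4$.

\medskip\noindent
{\bf Step~4:} The flow in $\lambda$.\\
By~\eqref{eq:Dlambda}, $\partial_\lambda\kappa_m$ is the joint cumulant under $P_\lambda$ of $m$ copies of $\mu_N$ and of $\mathcal M-\lambda\Vc$. The Leonov--Shiryaev formula for cumulants of products~\cite{LS} gives
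\[\partial_\lambda\kappa_m=N\sum_\pi\int\zeta\,\bigotimes_{B\in\pi}\kappa_{\sharp B}-\lambda N\sum_\pi\int\chi\,\bigotimes_{B\in\pi}\kappa_{\sharp B}.\]
Here $\pi$ runs over the partitions of $[m]\cup S$ in which every block meets $S$. The set $S$ labels the two variables of $\zeta$ or the three variables of $\chi$, and these variables are integrated out.

After multiplication by $N^{m-1}$, a term has norm at most $CN^{\sharp\pi-\sharp S}\prod_Ba_{\sharp B}$, with one exception. For $\chi$ this is clear. For $\zeta$ with two blocks, fix $\gamma'$ and integrate first over the block of $\gamma$, where $|\zeta(\cdot,\gamma')|$ is controlled by the weight in $\|\cdot\|_*$. The exception is $\zeta$ with one block, for which~(b) costs an extra factor $N^\eta$.

The bound can be improved when $\sharp\pi=\sharp S$ and one block has size $m+1$. All other blocks are then singletons. By~(a), one of their factors $\kappa_1(\lambda)$ can be replaced by $\kappa_1(\lambda)-\kappa_1(0)$, which gains $N^{-1/2}$.

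We have $1\le a_1\lesssim1$, $a_2\lesssim1$ and $a_m(0)\lesssim_m1$. For $m\ge3$ we thus obtain
\begin{multline}\label{eq:flow}
a_m(\lambda)\lesssim_{m,\eta}1+\int_0^\lambda\bigg(a_m+\sum_{\substack{i+j+l=m+3\\1\le i,j,l<m}}a_ia_ja_l\\
+N^{-\frac12}a_{m+1}+N^{\eta-1}a_{m+2}+N^{-2}a_{m+3}+N^{-1}\sum_{\substack{i+j=m+3\\i,j\ge2}}a_ia_j\bigg).
\end{multline}

\medskip\noindent
{\bf Step~5:} Proof that $a_m\lesssim_m1$.\\
Take $\eta=\frac12-g$. Suppose that, for some $u\ge0$,
\[\sup_{[0,1]}a_m\lesssim_mN^{(g(m-2)-u)_+}\qquad\text{for all }m\ge2.\]
This holds for $u=0$ by~\eqref{eq:rough}. We prove it for $u+\eta$ by induction on $m$, the case $m=2$ being unchanged.

By the hypothesis for $u$, each term on the second line of~\eqref{eq:flow} is $O(N^{(g(m-2)-u)_+-\eta})$. In the sum on the first line, at least two indices exceed $1$, so $(i-2)_++(j-2)_++(l-2)_+\le m-2$. By the induction hypothesis, that sum is $O(N^{(g(m-2)-u-\eta)_+})$. Gr\"onwall's inequality completes the induction.

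For each $m$, finitely many repetitions give
\begin{equation}\label{eq:kappa}
\|\kappa_m(1)\|_\TV\le C_mN^{1-m}.
\end{equation}
Letting $R\uparrow\infty$ proves Corollary~\ref{cor:cum}.

\medskip\noindent
{\bf Step~6:} From cumulants to correlations.\\
Let $c_m=\prod_{j<m}(1-j/N)$. Under $P_1$, as formal series,
\[\sum_m\frac{c_m}{m!}\langle\varphi^{\otimes m},\mathbf F_{N,m}\rangle=\E\prod_i\Big(1+\frac{\varphi(\gamma_i)}N\Big)=\exp\sum_{n\ge1}\frac1{n!}\Big\langle\big(N\log(1+\tfrac\varphi N)\big)^{\otimes n},\kappa_n\Big\rangle.\]
By~\eqref{eq:kappa}, the connected parts $\Gamma_m$ of the sequence $(c_m\mathbf F_{N,m})_m$, defined as in~\eqref{eq:correl}, are $O(N^{1-m})$ in total variation. Since $\sum_mc_mz^m/m!=(1+z/N)^N$, the connected parts of $(c_m)_m$ are $c_m'=(m-1)!(-N)^{1-m}$. Multiplying the two cluster expansions, we find
\[\Gamma_m=\sum_{\pi\vee\pi'=\{[m]\}}\ \prod_{B\in\pi}\mathbf G_{N,\sharp B}\prod_{B'\in\pi'}c'_{\sharp B'}.\]
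The terms with $\pi=\{[m]\}$ add up to $c_m\mathbf G_{N,m}$. By induction on $m$, each other term is $O(N^{\sharp\pi+\sharp\pi'-2m})$, and $\sharp\pi+\sharp\pi'\le m+1$ by connectedness. Hence $\|\mathbf G_{N,m}\|_\TV\lesssim_mN^{1-m}$ for large $N$, uniformly in $R$. For bounded $N$ there is nothing to prove.

Finally, if $\alpha=1$ in case~(B), then $\nu$ can be taken as large as we wish. Removing the conditioning changes $\mathbf G_{N,m}$ and $\kappa_m$ by $O(N^{2-\nu d})$, which is $O(N^{1-m})$ for $\nu d\ge m+1$.\qed

\section{Weighted $L^2$ estimates}\label{sec:L2}
This section proves Theorem~\ref{th:L2}. We drop the index $N$ and write $K_{ij}=K(x_i-x_j)$ and $F_A=F_{\sharp A}(z_A)$, and likewise for other functions. The linearized correlations of~\cite{DJ} are
\[H_m=\sum_{A\subset[m]}(-1)^{m-\sharp A}F_A\,f^{\otimes([m]\setminus A)}.\]
We use the following consequence of~\cite[Theorem~1.1 and Proposition~3.3]{DJ}. Under our assumptions there is $T_1>0$ such that for $2\le m\le N$ and $t\le T_1$,
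\begin{equation}\label{eq:DJ}
\|H_m(t)\|_{L^2(\Xd^m)}+\|G_m(t)\|_{L^2(\Xd^m)}\le C_mN^{-m/2}.
\end{equation}

In the particle system we may assume that $W$ is smooth and that the initial density is smooth and compactly supported. Indeed, mollification preserves~\eqref{eq:hypW} by Jensen's inequality. For fixed $N$, the approximate densities $F_N$ converge in $L^\infty_tL^1$ by Section~\ref{sec:bounded}. They then converge in $L^\infty_tL^2$, since the evolutions contract both $L^2$ and $L^\infty$. So do their marginals, by the weighted bound~\eqref{eq:CK} below. Thus~\eqref{eq:DJ} holds for sufficiently fine approximations.

\subsection{Norms adapted to translations}
The obstacle in the hierarchy for $G_m$ is the product $K_{ij}G_AG_B$ with $i\in A$ and $j\in B$, which $L^2$ norms do not control. Write $z+a$ for the configuration in which all positions are shifted by $a\in\T^d$. Given $\beta_0\le\beta$, let $\beta_t=\beta_0/(1+4\beta_0t)$. With $\Hc_m$ as in~\eqref{eq:energy}, define for $2\le p<\infty$,
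\[\|g\|_p^2=\int_{\Xd^m}\|g(z+\cdot)\|_{L^p(\T^d)}^2\,e^{\beta_t\Hc_m(z)}dz.\]
These norms increase with $p$, and $\|\cdot\|_2$ is the Gibbs-weighted $L^2$ norm. The shifts commute with
\[\mathcal L_m=\sum_i(v_i\cdot\nabla_{x_i}-\triangle_{v_i})+\frac1N\sum_{i\ne j}K_{ij}\cdot\nabla_{v_i}.\]

\begin{lem}\label{lem:norms}$ $
\begin{enumerate}[\rm(i)]
\item If $(\partial_t+\mathcal L_m)g=-\Div_vS$, and $S$ has scalar components $S^j$, then
\[\tfrac d{dt}\|g\|_p^2\le\beta_0dm\|g\|_p^2+p\textstyle\sum_j\|S^j\|_p^2.\]
\item $\|\int K_{i*}\,g\,dz_*\|_p\le C\|g\|_p$, uniformly in the number of variables.
\item If $[m]=A\sqcup B$, $N\ge m^2$, $p\ge4$, $i\in A$ and $j\in B$, then
\[\|g_Ah_B\|_p\le C\|g\|_p\|h\|_p,\qquad\|K_{ij}g_Ah_B\|_p\le C\|g\|_{2p}\|h\|_{2p}.\]
\end{enumerate}
\end{lem}

\begin{proof}
For~(i), view $g$ and $S$ as $L^p(\T^d)$-valued functions of $z$. The function $\Psi=\|\cdot\|_{L^p}^2$, regularized at $0$ if necessary, satisfies $0\le\Psi''[h,h]\le2(p-1)\|h\|_{L^p}^2$. By the chain rule,
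\[(\partial_t+\mathcal L_m)\Psi(g)+\Div_v(\Psi'(g)S)=\sum_j\Psi''(g)[\partial_{v^j}g,S^j-\partial_{v^j}g]\le\frac{p-1}2\sum_j\|S^j\|_{L^p}^2.\]
Integrate against $e^{\beta_t\Hc_m}$, which is invariant under the first-order part of $\mathcal L_m$. The claim then follows from
\begin{gather*}
(\partial_t+\triangle_v)e^{\beta_t\Hc_m}\le(\beta_0dm-\beta_t^2|v|^2)e^{\beta_t\Hc_m},\\
\beta_t\,v\cdot\Psi'(g)S\le\beta_t^2|v|^2\Psi(g)+\textstyle\sum_j\|S^j\|_{L^p}^2.
\end{gather*}

For~(ii), shift $x_*$ together with the other positions. Then use the Minkowski and Cauchy--Schwarz inequalities, with $\Hc_{m+1}\ge\Hc_m+\frac12|v_*|^2$ and $K\in L^2$.

For~(iii), average the integral over shifts $c$ of the group $B$ alone. The part of the weight that couples the two groups is
\[\Theta(c)=\exp\Big(\frac{\beta_t}N\sum_{i'\in A,\,j'\in B}W(x_{i'}-x_{j'}-c)\Big).\]
As $N\ge m^2$, Jensen's inequality bounds $\Theta^2$ by the average over $i',j'$ of $e^{\beta W(x_{i'}-x_{j'}-c)}$. By~\eqref{eq:hypW},
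\[\int\big(1+|K(x_i-x_j-c)|^2\big)\Theta(c)^2\,dc\le C.\]
Now consider the function $c\mapsto\|g(z_A+\cdot)h(z_B+c+\cdot)\|_{L^p}$. Its $L^p$ norm is the product of the $L^p$ norms of the two factors, which gives the first bound since $p\ge4$. It is bounded pointwise by the product of their $L^{2p}$ norms, which gives the second.
\end{proof}

\subsection{Proof of Theorem~\ref{th:L2}}
We proceed in three steps. The proof of each final estimate uses Lemma~\ref{lem:norms}(iii) for finitely many values of $m$, and we take $N$ large accordingly. For bounded $N$, the theorem follows from~\eqref{eq:CK}.

\medskip\noindent
{\bf Step~1:} Bounds on a time interval depending on $p$.\\
The BBGKY hierarchy reads
\begin{equation}\label{eq:bbgky}
(\partial_t+\mathcal L_m)F_m=-\Big(1-\frac mN\Big)\sum_{i=1}^m\Div_{v_i}\int K_{i*}F_{m+1}\,dz_*.
\end{equation}
By Lemma~\ref{lem:norms},
\begin{equation}\label{eq:Fm}
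\tfrac d{dt}\|F_m\|_p^2\le Cm\big(\|F_m\|_p^2+p\|F_{m+1}\|_p^2\big),\qquad F_{N+1}:=0.
\end{equation}
At time zero $\|F_m\|_p\le C^m$. To see this, bound $f_\circ$ by $\sup_xf_\circ$ and integrate the positions one at a time, using Jensen's inequality and~\eqref{eq:hypW}. Iterating~\eqref{eq:Fm} as in~\cite{BJS} gives $\|F_m(t)\|_p^2\le\sum_j\binom{m+j-1}jC^{m+j}(pt)^j$. Hence there is $t_p\in(0,T]$ such that
\begin{equation}\label{eq:CK}
\|F_m(t)\|_p\le C^m\qquad\text{for }t\le t_p,\ m\le N.
\end{equation}
Lemma~\ref{lem:norms}(i) with $S=(K\ast f)f$ also gives $\|f\|_p\le C_p$ on $[0,T]$.

Apply this first with $\beta_0=\beta$ and $p=4$, and let $T_*=T_1\wedge t_4$ and $\beta'=\beta/(1+4\beta T_*)$. By Lemma~\ref{lem:norms}(iii), $H_m$ and $G_m$ are bounded in $L^2(e^{\beta'\Hc_m})$ on $[0,T_*]$. From now on we take $\beta_0=\beta'/2$. The Cauchy--Schwarz inequality and~\eqref{eq:DJ} yield
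\begin{equation}\label{eq:quarter}
\|H_m\|_2+\|G_m\|_2\lesssim_mN^{-m/4}\qquad\text{on }[0,T_*],\quad m\ge2.
\end{equation}

\medskip\noindent
{\bf Step~2:} Proof that $\|F_m\|_p\lesssim_{m,p}1$ on all of $[0,T_*]$, for $4\le p<\infty$.\\
We use the noise of the center of mass. Let $\bar B=\frac1N\sum_iB^i$. The processes $V_i-\sqrt2\bar B$ and $X_i-\sqrt2\int_0^\cdot\bar B$ solve~\eqref{eq:sde} with the noises $B^i-\bar B$, so they are independent of $\bar B$. The variable $\sqrt2(\int_0^t\bar B-\frac t2\bar B(t))$ is independent of $\bar B(t)$, and is Gaussian with variance $t^3/(6N)$ in each coordinate. It shifts all positions at time $t$ by the same amount.

Let $\mathfrak g$ be its density on $\T^d$, and let $\star$ denote convolution along common shifts. We have shown that $F_m(t)$ is the convolution of $\mathfrak g$ with a nonnegative measure. Since $\mathfrak g\le2^{d/2}\mathfrak g\ast\mathfrak g$ pointwise, it follows that
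\[0\le F_m\le2^{d/2}\,\mathfrak g\star F_m.\]
For $t\ge t_p$ we have $\|\mathfrak g\|_{L^2}\lesssim_pN^{d/4}$. Take $m>d$, and express $F_m$ through $H_m$ and lower marginals. By Young's inequality, Lemma~\ref{lem:norms}(iii) and~\eqref{eq:quarter},
\[\|F_m\|_p\lesssim_{m,p}N^{d/4}\|H_m\|_2+1+\sum_{1\le j<m}\|F_j\|_p\lesssim_m1+\sum_{1\le j<m}\|F_j\|_p.\]
This closes the first $m-1$ inequalities in~\eqref{eq:Fm} on $[t_p,T_*]$. Gr\"onwall's inequality and~\eqref{eq:CK} prove the claim.

\medskip\noindent
{\bf Step~3:} Conclusion.\\
Let $g_{m,p}=\sup_{[0,T_*]}\|G_m\|_p$ for $4\le p<\infty$. By Step~2 and Lemma~\ref{lem:norms}(iii), $g_{m,p}\lesssim_{m,p}1$. Interpolating between $\|\cdot\|_2$ and $\|\cdot\|_{2p}$ and using~\eqref{eq:quarter}, we get
\begin{equation}\label{eq:seed}
g_{m,p}\lesssim_{m,p}N^{-\frac m{4p}},\qquad m\ge2.
\end{equation}

We need the hierarchy for correlation functions~\cite{HR,DJ}, which we derive in a compact form. For $i\in A$ set
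\[J_{i,A}=\int K_{i*}\Big(G_{A\cup\{*\}}+\sum_{B:\,i\in B\subset A}G_BG_{(A\setminus B)\cup\{*\}}\Big)dz_*.\]
With complements taken in $[m]$, the expansion~\eqref{eq:correl} gives
\[\int K_{i*}F_{m+1}\,dz_*=\sum_{A\ni i}J_{i,A}F_{A^c},\qquad(\sharp A)F_A=\sum_{\varnothing\ne B\subset A}(\sharp B)G_BF_{A\setminus B}.\]
Inserting these identities and~\eqref{eq:correl} in~\eqref{eq:bbgky}, we find by induction on $m$ that $(\partial_t+\mathcal L_m)G_m=-\sum_i\Div_{v_i}S_i$, where
\[S_i=\Big(1-\frac mN\Big)J_{i,[m]}+\frac1N\sum_{A:\,i\in A\subsetneq[m]}\ \sum_{j\in A^c}\big(K_{ij}G_A-J_{i,A}\big)G_{A^c}.\]
For $m\ge2$ we have $G_m|_{t=0}=0$. We apply Lemma~\ref{lem:norms}, and absorb the products of $G_1$ and $G_m$ in $J_{i,[m]}$ by Gr\"onwall's inequality. This gives
\begin{equation}\label{eq:boot}
g_{m,p}\lesssim_{m,p}g_{m+1,p}+\sum_{\substack{i+j=m+1\\i,j\ge2}}g_{i,p}g_{j,p}+\frac1N\sum_{m\le i+j\le m+1}g_{i,2p}g_{j,2p}+\frac1N\sum_{i+j+l=m+1}g_{i,p}g_{j,p}g_{l,p},
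\end{equation}
where all indices are at least $1$. We claim that for every integer $u\ge1$,
\begin{equation}\label{eq:ind}
g_{m,p}\lesssim_{m,p,u}N^{-\min(m-1,u)}\qquad\text{for all }m\ge1,\ 4\le p<\infty.
\end{equation}

To treat $u=1$, fix $p$ and suppose that $g_{m,p}\lesssim N^{-c}$ for all $m\ge2$. By~\eqref{eq:seed} this holds with $c=\frac1{2p}$. Then~\eqref{eq:boot} gives $g_{m,p}\lesssim g_{m+1,p}+N^{-\min(2c,1)}$. Iterating in $m$ up to a level where~\eqref{eq:seed} is at most $N^{-1}$, we can replace $c$ by $\min(2c,1)$. After finitely many repetitions, $c=1$.

Now assume~\eqref{eq:ind} for some $u\ge1$. For $i,j\ge2$ with $i+j=m+1$, we have
\[\min(i-1,u)+\min(j-1,u)\ge\min(m-1,u+1).\]
The last two terms of~\eqref{eq:boot} are $O(N^{-1-\min(m-2,u)})$. Hence $g_{m,p}\lesssim g_{m+1,p}+N^{-\min(m-1,u+1)}$. Iterating in $m$ and using~\eqref{eq:seed} once more proves~\eqref{eq:ind} for $u+1$.

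The choice $u=m-1$ proves the theorem, with $\beta_*=\beta_{T_*}$.\qed

\begin{thebibliography}{99}
\bibitem{BD} A.~Bernou and M.~Duerinckx. Uniform-in-time estimates on corrections to mean field for interacting Brownian particles. arXiv:2405.19306.
\bibitem{BDM} A.~Bernou, M.~Duerinckx, and M.~M\'enard. Creation of chaos for interacting Brownian particles. arXiv:2504.09917.
\bibitem{BGSS} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond, and S.~Simonella. Statistical dynamics of a hard sphere gas: fluctuating Boltzmann equation and large deviations. \emph{Ann. of Math.} 198, 2023.
\bibitem{BJS} D.~Bresch, P.-E.~Jabin, and J.~Soler. A new approach to the mean-field limit of Vlasov--Fokker--Planck equations. \emph{Anal. PDE} 18, 2025.
\bibitem{DHM} Y.~Deng, Z.~Hani, and X.~Ma. Long time derivation of the Boltzmann equation from hard sphere dynamics. arXiv:2408.07818.
\bibitem{D} M.~Duerinckx. On the size of chaos via Glauber calculus in the classical mean-field dynamics. \emph{Comm. Math. Phys.} 382, 2021.
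\bibitem{DJ} M.~Duerinckx and P.-E.~Jabin. Correlation estimates for Brownian particles with singular interactions. arXiv:2510.01507.
\bibitem{DJ2} M.~Duerinckx and P.-E.~Jabin. A duality method for mean-field limits with singular interactions: The 2D Vlasov--Poisson equation and fluctuations. arXiv:2608.04104.
\bibitem{DJ3} M.~Duerinckx and P.-E.~Jabin. Approximate Liouville flow method for mean field. arXiv:2612.40996.
\bibitem{FW} X.~Feng and Z.~Wang. Modulated Gibbs measure and mean-field limit for 3D Vlasov--Poisson--Fokker--Planck equations. arXiv:2609.08640.
\bibitem{HZZ} Z.~Hao, X.~Zhang, and X.~Zhao. Quantitative propagation of chaos and fluctuations for kinetic McKean--Vlasov SDEs with singular interaction kernels. arXiv:2607.13379.
\bibitem{HR} E.~Hess-Childs and K.~Rowan. Higher-order propagation of chaos in $L^2$ for interacting diffusions. arXiv:2310.09654.
\bibitem{Ja} J.-F.~Jabir. Rate of propagation of chaos for diffusive stochastic particle systems via Girsanov transformation. Preprint, 2019.
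\bibitem{JW} N.~Jiang and J.~Wu. Quantitative propagation of chaos in total variation for unregularized Vlasov--Riesz--Fokker--Planck systems. arXiv:2609.23709.
\bibitem{KJ} N.~Khoury and P.-E.~Jabin. Quantitative estimates for mean-field limits and correlation functions through a duality framework. arXiv:2605.02058.
\bibitem{KP} R.~Koteck\'y and D.~Preiss. Cluster expansion for abstract polymer models. \emph{Comm. Math. Phys.} 103, 1986.
\bibitem{LS} V.~P.~Leonov and A.~N.~Shiryaev. On a method of calculation of semi-invariants. \emph{Theory Probab. Appl.} 4, 1959.
\bibitem{Pe} O.~Penrose. Convergence of fugacity expansions for classical systems. In \emph{Statistical Mechanics: Foundations and Applications}, Benjamin, 1967.
\bibitem{Po} J.~Polchinski. Renormalization and effective Lagrangians. \emph{Nuclear Phys. B} 231, 1984.
\bibitem{PY} A.~Procacci and S.~A.~Yuhjtman. Convergence of Mayer and virial expansions and the Penrose tree-graph identity. \emph{Lett. Math. Phys.} 107, 2017.
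\bibitem{Tr} D.~Trevisan. Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients. \emph{Electron. J. Probab.} 21, 2016.
\bibitem{FCLT} \emph{A quantitative functional central limit theorem for kinetic Coulomb and Riesz systems with velocity diffusion.} Preprint, arXiv:2612.39157.
\bibitem{UT} \emph{Uniform-in-time propagation of chaos for the three-dimensional repulsive Vlasov--Poisson--Fokker--Planck system.} Preprint, arXiv:2612.26355.
\end{thebibliography}

\end{document}
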